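\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Primes and polynomial values with restricted digits in several bases}
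\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Take any number of sufficiently large, pairwise coprime bases. In each of them, forbid either one digit or all the digits above a threshold. We prove that infinitely many primes obey all these restrictions at once, and that their counting function has the exponent predicted by independence. The same holds for the values of a polynomial. Both results come from a counting theorem with small relative error, valid at suitable scales for every measure on $\Z$ whose characteristic function satisfies a bound of Weyl type. The main step is a bound, uniform in the number of digits, for a weighted count of near-relations between fractions written in the different bases.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $s_b(n)$ be the sum of the digits of $n$ in base $b$. The difference $s_b(n+a)-s_b(n)$ records the number of carries in the addition of $n$ and $a$. Emme and Hubert \cite{EH} proved that, for $b=2$ and a typical large $a$, its distribution is close to a normal law. Cusick's conjecture on the same distribution has now been proved by Cheng \cite{Ch}.

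These distributions go back to B\'esineau \cite{Be}, who used them for a question of Gelfond: are the expansions of an integer in coprime bases independent? For sums of digits in residue classes the answer is yes \cite{Be,Ki}. Gelfond also asked about the digits of primes and of polynomial values; see \cite{MR} and, for large bases, \cite{DMR}.

Here we study the three questions together, for events that constrain \emph{every} digit. An example is the absence of carries in $n+n$. Such events are so rare that limit laws say nothing about them.

In one base, Maynard proved that infinitely many primes miss a given decimal digit \cite{Ma1}, and he counted primes and polynomial values with restricted digits in a large base \cite{Ma2}. In several bases, earlier work concerns the existence of integers. Erd\H{o}s, Graham, Ruzsa and Straus \cite{EGRS} found infinitely many $n$ such that $n+n$ has no carry in two given odd prime bases. Yu \cite{Yu} and Yavicoli and Yu \cite{YY} found integers missing a digit in many large bases. Croot, Mousavi and Schmidt \cite{CMS} and Bloom and Croot \cite{BC} found integers whose digits are small in many large bases, with $\eps\log n$ exceptions. These constructions do not produce primes. We know of no earlier theorem giving primes with restricted digits in two coprime bases.

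\subsection{Results}

Throughout, $r\ge2$ and $b_1,\dots,b_r$ are pairwise coprime integers.

\begin{definition}
A set $D\subset\{0,\dots,b-1\}$ is \emph{$\delta$-basic} if it omits exactly one digit, or if it is an initial segment with at least $b^{1-\delta}$ elements. Given such a set $D_i$ for each base $b_i$, let $\cA$ be the set of positive integers all of whose base $b_i$ digits lie in $D_i$, for every $i$. Put
$$\vartheta=\sum_{i=1}^r\Big(1-\frac{\log|D_i|}{\log b_i}\Big).$$
\end{definition}

\begin{theorem}\label{t.primes}
For every $r$ there are $\delta>0$ and $b_0$ such that, if all $b_i\ge b_0$ and the $D_i$ are $\delta$-basic, then
$$\#\{p\le X \text{ prime}:\ p\in\cA\}=X^{1-\vartheta+o(1)}.$$
Moreover, for every large $X$ there is $N=X^{1-o(1)}$ such that the number of primes in $\cA\cap(N/2,N]$ is $\asymp N^{1-\vartheta}/\log N$.
\end{theorem}

\begin{theorem}\label{t.poly}
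Let $P\in\Z[x]$ have degree $d\ge1$ and positive leading coefficient. For every $r$ there are $\delta>0$ and $b_0$ such that, if all $b_i\ge b_0$ and the $D_i$ are $\delta$-basic, then
$$\#\{1\le n\le X:\ P(n)\in\cA\}=X^{1-d\vartheta+o(1)}.$$
\end{theorem}

By Kummer's theorem, an odd prime $b$ does not divide $\binom{2n}{n}$ exactly when all the base $b$ digits of $n$ are less than $b/2$. So we get the following, with the exponent given by Pomerance's heuristic \cite{Po}.

\begin{corollary}
If $b_1,\dots,b_r$ are distinct primes, large in terms of $r$, then there are infinitely many primes $p$ such that $\binom{2p}{p}$ is coprime to $b_1\cdots b_r$. Equivalently, $s_{b_i}(2p)=2s_{b_i}(p)$ for all $i$.
\end{corollary}

Both theorems follow from a statement in which the allowed digits may change with the position. We write $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from $x$ to $\Z$.

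\begin{definition}
A set $D\subset\{0,\dots,b-1\}$ is \emph{$\delta$-admissible} if $|D|\ge b^{1-\delta}$ and $D$ is a union of at most $b^\delta$ intervals. A probability measure $\mu$ on the positive integers is \emph{$(N,\sigma,L)$-spread} if, for all $\alpha\in\R$,
$$\Big|\sum_n\mu(n)e(n\alpha)\Big|\le L\,Q_N(\alpha)^{-\sigma},\qquad\text{where } Q_N(\alpha)=\min_{q\ge1}\,(q+N\|q\alpha\|).$$
\end{definition}

\begin{theorem}\label{t.main}
Let $r\ge2$ and $0<\sigma\le1$. For every sufficiently small $\delta>0$ (in terms of $r,\sigma$) and every $\eps>0$, there is $b_0$ with the following property. Let all $b_i\ge b_0$, and let $J_1,\dots,J_r\subset[0,1)$ be finite unions of intervals, each of measure at least $1-1/(10r)$. Then for every large $X$ there is a real $N\le X$, with $N=X^{1-o(1)}$ and $\log_{b_i}N\in J_i+\Z$ for all $i$, for which the following holds.

Choose any $\delta$-admissible sets $D_{i,k}$ of base $b_i$ digits, for $1\le i\le r$ and $0\le k<\lfloor\log_{b_i}N\rfloor$. Let $\mathcal E$ be the set of integers whose digit of $b_i^k$ lies in $D_{i,k}$ for all these $(i,k)$. Then every $(N,\sigma,L)$-spread measure $\mu$ satisfies
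$$|\mu(\mathcal E)-\mathfrak p|\le\eps L\,\mathfrak p,\qquad\text{where }\mathfrak p=\prod_{i,k}\frac{|D_{i,k}|}{b_i}.$$
\end{theorem}

\begin{remark}
The scale $N$ has to be chosen, because the leading digits in two bases are correlated when powers of these bases nearly coincide close to $N$. The proof does not tell us how large $X$ must be. The bases must be large, so Graham's question on the bases $3,5,7$ (see \cite{BC}) is not answered here.
\end{remark}

\subsection{Outline of the paper}

The Fourier expansion of the indicator of $\mathcal E$ involves the frequencies $\xi_1+\dots+\xi_r$ with $\xi_i\in\Z[1/b_i]$. In one base the frequencies are well spaced. In several bases there are about $N^r$ of them, and we must control those within about $1/N$ of a given point. We call these near-relations.

Section \ref{s.freq} attaches a cost to each frequency and treats frequencies with a bounded number of digit positions by averaging over $N$.

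Section \ref{s.count} proves the main estimate, Proposition \ref{p.tube}. In Subsections \ref{s.sub} to \ref{s.pred} we use the Subspace Theorem to show that a random near-relation, read block by block, can be predicted with few mistakes. In Subsection \ref{s.code} an induction on dimension shows that mistakes carry little entropy, except at certain rich positions. In Subsection \ref{s.clear} we create long runs of zeros after these positions, and a linear form in logarithms shows that few of them remain.

Section \ref{s.proofs} chooses $N$ and proves the theorems.

\subsection{Acknowledgement}

Several ideas are borrowed. Bounding the sum of the Fourier coefficients of a digit set is the method of \cite{Ma2}. Lemma \ref{l.sep} is a quantitative relative of the separation lemmas in \cite{CMS,BC}. Applying linear forms in logarithms at a gap in the digits is due to Stewart \cite{St}, and the quantitative Subspace Theorem was applied to digits in \cite{BE}. Subsection \ref{s.pred} is inspired by the container method \cite{BMS,ST}, and Subsection \ref{s.clear} by an inequality of Samorodnitsky \cite{Sa}. The choice of $N$ follows the method of Peres and Schlag \cite{PS}.

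\section{Frequencies and their cost}\label{s.freq}

Fix $r$ and $\sigma$. Fix $\delta\le\sigma/(200r)$, small enough for Lemma \ref{l.short}, and bases that are large in terms of $r,\sigma,\delta$. Constants $C$ and implied constants may depend on all these data. Constants $C_r$ depend only on $r$. Both may change from line to line.

We use the following consequence of \cite{BW}. Let $\alpha\in\Q^*$ have logarithmic height $h(\alpha)$, let $n,n'\in\Z$, and suppose that $\alpha b_i^nb_j^{n'}\ne1$. Then
\begin{equation}\label{e.baker}
|\alpha b_i^nb_j^{n'}-1|\ge\exp\big(-C(1+h(\alpha))\log(2+|n|+|n'|)\big).
\end{equation}

\subsection{Marks and cost}

Let $\Lambda=\prod_i\Z[1/b_i]\subset\R^r$, and write $\Sigma\xi=\xi_1+\dots+\xi_r$. For $x\in\R$ put $K_i(x)=\lfloor x/\log b_i\rfloor$ and $\Lambda_x=\prod_i b_i^{-K_i(x)}\Z$.

\begin{definition}
Each $\xi\in\Lambda$ has a unique finite expansion $\xi_i=\sum_{k\in\Z}h_{ik}b_i^{-k}$ with integers $-b_i/2<h_{ik}\le b_i/2$. The position $(i,k)$ has \emph{time} $k\log b_i$. It is a \emph{mark} of $\xi$ if $h_{ik}\ne0$. We write $w_I(\xi)$ for the number of marks with time in $I$. The \emph{truncation} $\xi^x\in\Lambda_x$ keeps the digits of time at most $x$. Finally, $\Xi(x,t)$ is the set of $\xi$ all of whose marks have time in $(x,t]$.
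\end{definition}

The digits after position $(i,k)$ contribute at most $\frac23b_i^{-k}$ in absolute value. Hence $|\xi-\xi^x|\ll e^{-x}$, and $|\xi|\asymp e^{-x}$ if the first mark of $\xi$ has time $x$. Distinct points of $\Lambda_x$ are at least $e^{-x}$ apart.

\begin{definition}
Put $B_i=b_i^{1-3\delta}$ and $\kappa_i(y)=\frac12\log(1+B_i^2\sin^2\pi y)$. The \emph{cost} of $\xi$ on a set $I$ of times is
$$c_I(\xi)=\sum_{(i,k):\ k\log b_i\in I}\kappa_i(b_i^{k-1}\xi_i).$$
We write $c=c_\R$.
\end{definition}

The term $(i,k)$ depends only on $h_{ik},h_{i,k+1},\dots$. At a mark we have $\|b_i^{k-1}\xi_i\|\ge1/(3b_i)$, so $c_I\ge\gamma w_I$ for a constant $\gamma>0$. Since $\kappa_i$ is Lipschitz, summing a geometric series gives, for every $I$,
\begin{equation}\label{e.add}
c_I(\xi)=c_I(\xi^x)+c_I(\xi-\xi^x)+O(e^x|\xi-\xi^x|),\qquad c_{(-\infty,x]}(\xi-\xi^x)\ll1.
\end{equation}
The error term is always $O(1)$.

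Put $\tau_0=1-\delta$. For large $b_i$, comparison with $\sum_{h\le b_i}(b_i/B_ih)^{\tau_0}$ gives
$$\sum_{h\bmod b_i}\ \sup_{|y|\le1}e^{-\tau_0\kappa_i((h+y)/b_i)}\le b_i^{5\delta}.$$
Suppose that an interval $I$ contains $n_i$ positions of base $b_i$. For any family of frequencies that are distinguished by their digits in $I$, we get
\begin{equation}\label{e.l1}
\sum_\xi e^{-\tau_0c_I(\xi)}\le\prod_ib_i^{5\delta n_i}\ll e^{5r\delta|I|}.
\end{equation}

\begin{lemma}\label{l.digit}
If $D$ is $\delta$-admissible in base $b_i$, then $|D|^{-1}|\sum_{h\in D}e(hy)|\le e^{-\kappa_i(y)}$ for all $y$.
\end{lemma}

\begin{proof}
Drop the index $i$ and put $s=|\sin\pi y|$. Summing over each interval bounds the left side by $b^{-\delta}/(Bs)$, which suffices if $Bs\ge2b^{-\delta}$. Otherwise let $M=\lfloor b^{1-2\delta}/10\rfloor$, so that $M\|y\|\le1/10$. At least nine tenths of $D$ can be tiled by intervals of $M$ digits. The left side is therefore at most $1-c_0M^2s^2$, with $c_0>0$ absolute. For large $b$ this is at most $1-B^2s^2\le e^{-\kappa(y)}$.
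\end{proof}

Put $\Gamma(y)=(1+y^2)^{-\sigma/4}$ and, for $\tau_0\le\tau\le1$,
$$U_\tau(x,t)=\sum_{\xi\in\Xi(x,t)}e^{-\tau c(\xi)}\,\Gamma(e^t\Sigma\xi).$$
The term $\xi=0$ equals $1$. For $\beta>0$, the function $(1+s)^{-\beta}$ is a mixture of the functions $e^{-us}$ with $u>0$. It follows that $\Gamma$ and $e^{-\beta c_I}$ are positive definite.

\begin{lemma}\label{l.shift}
(a) Let $\varphi\ge0$ be positive definite on $\Lambda_t$, and let $\Psi\ge0$ be continuous and positive definite on $\R^r$. Then $\sum\varphi(\xi)\Psi(\xi-\xi_0)\le\sum\varphi(\xi)\Psi(\xi)$ for all $\xi_0\in\R^r$.

(b) For all $y\in\R$ we have $\sum_{\xi\in\Xi(x,t)}e^{-\tau c(\xi)}\Gamma(e^t(\Sigma\xi-y))\ll U_\tau(x,t)$.
\end{lemma}

\begin{proof}
(a) By multiplying $\varphi$ by wider and wider Gaussians, we may assume that it is summable. Then $\widehat\varphi\ge0$. By Bochner's theorem the sum is the integral of $\widehat\varphi(u)e(-\xi_0\cdot u)$ against a positive measure, so it is largest at $\xi_0=0$.

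(b) Let $\Delta(\xi)=\prod_i\max(0,1-e^{x+C}|\xi_i|)$. This function is positive definite, and for large $C$ its support in $\Lambda_t$ lies in $\Xi(x,t)$. Split off the digits up to time $x+C'$, with $C'$ so large that $\Delta\ge1/2$ on what remains. These digits have $O(1)$ values. Now use \eqref{e.add}, and (a) with $\varphi=\Delta e^{-\tau c}$.
\end{proof}

\subsection{Short windows}

\begin{lemma}\label{l.sep}
There are $c_1>0$ depending only on $r$, and $c_2>0$ depending on the bases, with the following property. Let $A\in\R^r\setminus\{0\}$ and $\eta>0$. In any interval of length $T\ge C$, the proportion of $t$ such that
$$\Big|\sum_iA_ib_i^{-K_i(t)}\Big|\le\eta\max_i|A_i|b_i^{-K_i(t)}$$
is at most $C_r(\eta+T^{-c_2})^{c_1}$.
\end{lemma}

\begin{proof}
In this proof implied constants depend only on $r$. We may assume $\eta\le1/2$. We use induction on the number of non-zero $A_i$. If there is only one, there is no such $t$.

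Let $\beta$ be the proportion, and put $y_l=A_lb_l^{-K_l(t)}$. There are $i\ne j$ and a set $E$ of solutions, of measure $\gg\beta T$, on which $|y_i|$ is the maximum and $|y_j|\ge|y_i|/(2r)$. The integral of $|E\cap(E-u)|$ over $u$ is $|E|^2$. So $|E\cap(E-u)|\gg\beta^2T$ for a set of $u\in[-T,T]$ of measure $\gg\beta^2T$.

By \eqref{e.baker} and the Erd\H{o}s--Tur\'an inequality, the multiples of $\log b_i/\log b_j$ are equidistributed modulo $1$ with a power saving. Hence, unless $\beta^2\ll T^{-c_2}$, we can choose such a $u$ with $\|n\log b_i/\log b_j\|\gg\beta^2$ for both $n\in K_i(u)+\{0,1\}$.

The integers $n_l=K_l(t+u)-K_l(t)$ lie in $K_l(u)+\{0,1\}$. They are all constant on a subset of $E\cap(E-u)$ of measure $\gg\beta^2T$. Put $\theta_l=b_i^{n_i}b_l^{-n_l}$, so that $\theta_i=1$ and $|\theta_j-1|\gg\beta^2$. On this subset both $|\sum y_l|$ and $|\sum\theta_ly_l|$ are at most $\eta|y_i|$. Therefore
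$$\Big|\sum_l(\theta_l-1)y_l\Big|\ll\eta\beta^{-2}\max_l|(\theta_l-1)y_l|.$$
This sum has fewer terms. By induction $\beta^2\ll(\eta\beta^{-2}+T^{-c_2})^{c_1}$, which gives the claim with a smaller $c_1$.
\end{proof}

\begin{lemma}\label{l.short}
Let $\delta$ be small in terms of $r$ and $\sigma$.

(a) There is $C$ such that, for every $\ell$, the mean of $t\mapsto U_{\tau_0}(t-\ell,t)$ on every sufficiently long interval is at most $C$.

(b) Let $\eps_0>0$, and let the bases be large in terms of $r,\sigma,\delta,\eps_0$. For every $\ell$, we have $U_{\tau_0}(t-\ell,t)\le1+\eps_0$ on at least four fifths of every sufficiently long interval.
\end{lemma}

\begin{proof}
Write $\xi_i=A_ib_i^{-K_i(t)}$ and $u_i=e^tb_i^{-K_i(t)}\ge1$. Then $c(\xi)=c(A)$ and $e^t\Sigma\xi=\sum A_iu_i$. The vector $A$ lies in a finite subset of $\Z^r$ depending on $\ell$.

Let $\theta\in\{0,1/(10r)\}$, and keep only those $t$ with $u_i\ge b_i^\theta$ for all $i$. For $A\ne0$ we then have $\max|A_i|u_i\ge M$, where $M=\prod_{A_i\ne0}(|A_i|b_i^\theta)^{1/r}$. Outside the set of Lemma \ref{l.sep} with $\eta=M^{-1/2}$, we have $\Gamma(\sum A_iu_i)\le M^{-\sigma/4}$. So on long intervals the contribution of $A$ to the mean is at most
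$$C_r\,e^{-\tau_0c(A)}\prod_{A_i\ne0}(|A_i|b_i^\theta)^{-c_3},$$
where $0<c_3\le1$ depends only on $r$ and $\sigma$. If $A_i$ has $n$ digits then $|A_i|\ge b_i^{n-1}/3$. By \eqref{e.l1}, the total over $A\ne0$ is at most
$$C_r\Big(\prod_i\Big(1+3\sum_{n\ge1}b_i^{5\delta n-c_3(n-1+\theta)}\Big)-1\Big).$$
Assume $\delta\le c_3/(100r)$. For $\theta=0$ this is finite, which gives (a). For $\theta=1/(10r)$ it tends to $0$ as the bases grow, and the discarded $t$ have density at most $1/10$. Markov's inequality gives (b).
\end{proof}

\section{Counting near-relations}\label{s.count}

\begin{definition}
Let $W$ be a subspace of $\ker\Sigma$ of dimension $d$, and let $a\le z\le t$. A \emph{tube} of dimension $d$ with parameters $(a,z,t)$ is a set
$$\cT=\{\xi\in\Lambda_z:\ |\xi-\xi_0|\le e^{-a},\ \dist(\xi-\xi_0,W)\le e^{-t}\},$$
where $\xi_0\in\R^r$. For $\cG\subset\cT$ we put
$$Z_\tau(\cG)=\sum_{\xi\in\cG}e^{-\tau c_{(a,z]}(\xi)},\qquad\lambda=1+\log\frac{2+t-a}{2+t-z}.$$
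\end{definition}

If the two radii are multiplied by constants, the resulting set is covered by $O(1)$ tubes with the same parameters. This section proves the following estimate.

\begin{proposition}\label{p.tube}
For $\tau_0<\tau\le1$, every tube satisfies $\log Z_\tau(\cT)\le C_\tau\lambda^2$.
\end{proposition}

\subsection{Sums of almost $S$-units}\label{s.sub}

Let $S$ consist of the infinite place and the primes dividing $b_1\cdots b_r$. We use the interval result of Evertse and Ferretti in the following form.

\begin{theorem}[{\cite[Theorem 2.3]{EF}}]\label{t.EF}
Let $n\ge2$ and $0<\eta\le1$. For $v\in S$, let $L_{1v},\dots,L_{nv}$ be independent rational linear forms in $n$ variables. There are a finite list of proper subspaces of $\Q^n$ and a constant $C'$ with the following property. Let $\Theta\ge1$, and let $e_{lv}$ be reals with $|e_{lv}|\le\Theta$ and $\sum_{l,v}e_{lv}\le-\eta$. Then, for all but $C'\Theta^3$ integers $k\ge0$, the $S$-integral solutions $y$ of
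$$|L_{lv}(y)|_v\le\exp(2^ke_{lv})\qquad(1\le l\le n,\ v\in S)$$
lie in one subspace of the list.
\end{theorem}

Here is the translation from \cite{EF}. Put $\Theta'=2|S|\Theta$, $c_{lv}=(e_{lv}-\frac1n\sum_je_{jv})/\Theta'$ and $Q=\exp(2^k\Theta')$. Outside $S$ use the coordinate forms and zero exponents. The twisted height of a solution is then at most $Q^{-2\delta'}$, with $\delta'=\eta/(2n\Theta')$. For $k$ beyond a bound independent of $\Theta$, the cited theorem places the solutions in its exceptional subspace, unless $Q$ lies in one of $O(\Theta^2\log2\Theta)$ intervals $[Q_j,Q_j^{O(\Theta)})$. Each interval accounts for $O(\log2\Theta)$ values of $k$. As stated just before that theorem, the exceptional subspace belongs to a finite collection depending only on the forms.

From now on put $\eta_0=1/(4r)$.

\begin{lemma}\label{l.groups}
Split $\{1,\dots,n\}$ into groups, and put $\eta_1=\eta_0/(8n|S|)$. Let $\Theta\ge1$, and let $g_{lv}\in[-\Theta,\Theta]$ satisfy $\sum_{v\in S}g_{lv}=0$ for each $l$. Suppose that $\sum_v\max(g_{lv},g_{l'v})\ge1$ whenever $l,l'$ are in different groups. Then the following holds for all but $O_n(\Theta^3)$ integers $k\ge0$, with $\ell=2^k$. If $y_1,\dots,y_n$ are $S$-integers with $\big|\log|y_l|_v-g_{lv}\ell\big|\le\eta_1\ell$ for all $l$ and $v$, then
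$$\Big|\sum_ly_l\Big|\ge e^{-\eta_0\ell}\max_{G\text{ a group}}\Big|\sum_{l\in G}y_l\Big|.$$
\end{lemma}

\begin{proof}
For each fixed rational form $L=\sum\alpha_ly_l$ we prove two claims, outside $O_L(\Theta^3)$ values of $k$:
\begin{itemize}
\item[(i)] if $L(y)=0$, then each group sum $\sum_{l\in G}\alpha_ly_l$ vanishes;
\item[(ii)] $|L(y)|$ is at least $e^{-\eta_0\ell}$ times the absolute value of each group sum.
\end{itemize}
We use induction on the size of the support of $L$. We may assume that the support meets two groups.

Suppose that $y$ satisfies a non-trivial relation, taken from a finite list depending on $L$, whose support lies in one group and in the support of $L$. Subtracting a multiple of it shortens $L$ and changes no group sum, so the induction hypothesis applies. It is therefore enough to find such a relation.

For (i), a support of size two is impossible for large $k$, since $h(y_l/y_{l'})\ge\ell/2$. Otherwise apply Theorem \ref{t.EF} on the hyperplane $L=0$. At each place $v$, use all the variables of the support except one with largest $g_{lv}$. The exponents add up to at most $-1+\eta_0/8$. We obtain a second relation, from a finite list, which is not proportional to $L$. Combining the two gives a shorter non-trivial relation. Its group sums vanish by induction, and one of them is the relation we want.

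If (ii) fails, apply Theorem \ref{t.EF} with the variables of the support at every place, except that at infinity $L$ replaces a variable with largest $g_{l\infty}$. For large $k$ the exponents add up to at most $-\eta_0/4$. We obtain a non-trivial relation from a finite list, and (i) splits it into groups.
\end{proof}

\subsection{Chains of light relations}

A dyadic interval of \emph{level} $k$ is an interval $H=[j2^k,(j+1)2^k)$. Let $H^+=[j2^k,(j+2)2^k)$, and let $H_k(x)$ be the dyadic interval of level $k$ containing $x$. Let $\nu$ be a large integer.

\begin{definition}
A frequency is \emph{heavy} on a dyadic interval $H$ of level $k$ if the times of its marks in $H^+$ meet more than $\nu^2$ dyadic intervals of level $k-\nu$.

A \emph{light relation at $(x,k)$} is a vector $v=\xi-\xi'$ such that:
\begin{itemize}
\item $\xi,\xi'\in\Lambda$ have no mark up to time $x$ and are not heavy on $H_k(x)$;
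\item their truncations at time $x+2^k/(8r)$ differ;
\item $|\Sigma v|\le2r\,e^{-x-2^k}$.
\end{itemize}
\end{definition}

We have
\begin{equation}\label{e.heavy}
\text{a frequency with $w$ marks is heavy on at most $3w/\nu$ dyadic intervals.}
\end{equation}
Indeed, at most $w$ dyadic intervals have marks in both halves. If $H$ is heavy, then $H^+$ contains at least $\nu^2-1$ of these with level in $(k-\nu,k]$. Each of them is counted for at most $2\nu$ intervals $H$.

\begin{definition}
Let $\rho$ be an integer-valued function on the integers $m\ge m_*$. A \emph{chain} of length $n$ consists of reals $x_1,\dots,x_n$ and integers $k_2\le\dots\le k_n$ such that, for each $j\ge2$:
\begin{itemize}
\item $|x_j-x_l|\ge3\cdot2^{k_j}$ for all $l<j$;
\item for some $m\ge m_*$ we have $\diam\{x_1,\dots,x_j\}\le2^m$ and $m-\rho(m)\le k_j\le m$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p.chain}
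For every large $\nu$ there are $m_*$ and $\rho$, with $0\le\rho(m)\le\log_2m$ and
$$\sum_m2^{-(r+5)\rho(m)}<\infty,$$
for which the following is impossible: there are a chain of length $r$ and vectors $v_1,\dots,v_r$ such that $v_l$ is a light relation at $(x_l,k_j)$ whenever $l\le j$ and $j\ge2$.
\end{proposition}

It will be important that the exponent $r+5$ does not depend on $\nu$.

\begin{proof}
\emph{Choice of $\rho$.} Let $R\ge1$, $\ell=2^k$ and $2\le j\le r$. Consider light relations $v_l$ at $(x_l,k)$ for $l\le j$, where the $x_l$ have diameter at most $2^R\ell$ and $|x_j-x_l|\ge3\ell$ for $l<j$. Let $v'_l$ be obtained by truncating the two frequencies that define $v_l$ at time $x_l+\ell$. Its $i$-th coordinate is a sum of at most $2\nu^2$ terms $Ab_i^{-n}$, with $A$ a non-zero integer, $|A|\ll\exp(2^{-\nu}\ell)$ and $n\log b_i\in(x_l,x_l+\ell]$.

Take the minor of $(v'_1,\dots,v'_j)$ on a set $I$ of $j$ columns, multiply it by $\prod_{i\in I}b_i^{K_i(x_1)}$, and expand it completely. We get at most $r!(2\nu^2)^r$ terms $y=Au$, where $u$ is a product of powers of the bases and $|A|\ll\exp(r2^{-\nu}\ell)$. Group the terms by the column $i$ in which $v'_j$ is used. Between group $i$ and another group, the exponents of $b_i$ differ by at least $2\ell/\log b_i$. So the ratio of the two values of $u$ has height at least $2\ell$.

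Consider the array of the numbers $\ell^{-1}\log|u|_v$. Up to $O(1)$, it is determined by the permutations attached to the terms and by the numbers $(x_l-x_1)/\ell\in[-2^R,2^R]$. Hence all possible arrays are covered by $O_\nu(2^{rR})$ cubes of side $\eta_1/2$. Pick one array that occurs in each cube. If $\nu$ and then $k$ are large, we have $\log|A|\le\eta_1\ell/2$, so Lemma \ref{l.groups} applies with $\Theta\ll2^R$. Thus, for all but $O_\nu(2^{(r+3)R})$ values of $k$, we always have
\begin{equation}\label{e.minor}
|{\det}_I(v'_1,\dots,v'_j)|\ge e^{-\eta_0\ell}\max_{i\in I}|v'_{j,i}|\,|{\det}_{I\setminus i}(v'_1,\dots,v'_{j-1})|.
\end{equation}

Let $\rho(m)$ be the largest $R\le\log_2m$ such that no $k\in[m-R,m]$ is exceptional for $R$, or $0$ if there is none. Then $\#\{m:\rho(m)<R\}\ll_\nu2^{(r+4)R}$, which gives the convergence. Take $m_*$ large.

\emph{No chain.} First, a light relation at $(x,k)$ satisfies $e^x|v|\ge e^{-\eta_0\ell}$. Indeed, for large $\nu$ and $k$ there is $y\in[x+\eta_0\ell/2,x+3\eta_0\ell/4]$ such that neither frequency has a mark in $(y,y+C]$. The truncations at $y$ are at least $e^{-y}$ apart, and the tails are $O(e^{-y-C})$.

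Suppose that a chain as in the statement exists. Put $\bar v_l=e^{x_l}v_l=O(1)$ and $k_1=k_2$. We show by induction that
$$|\bar v_1\wedge\dots\wedge\bar v_j|\ge\exp(-3j\eta_02^{k_j}).$$
The case $j=1$ has just been seen. Let $j\ge2$ and $\ell=2^{k_j}$. Choose $i$ with $|\bar v_{j,i}|\gg e^{-\eta_0\ell}$. The columns of the matrix with rows $\bar v_1,\dots,\bar v_{j-1}$ add up to $O(e^{-\ell})$. If its largest minor uses column $i$, replace this column by minus the sum of the others. We find a minor of size $\gg e^{-3(j-1)\eta_0\ell}$ that avoids column $i$. Truncation changes the entries by $O(e^{-\ell})$, so \eqref{e.minor} completes the induction.

For $j=r$ the determinant is at least $e^{-3\ell/4}$. But its columns add up to $O(e^{-\ell})$, which is a contradiction.
\end{proof}

The next lemma is purely combinatorial.

\begin{lemma}\label{l.comb}
Suppose that $\rho\ge30$ and $\sum_{m\ge m_*}2^{-(r+5)\rho(m)}\le1$. Let $Y_0\subset\R$ be finite and $2^{m_*}$-separated, and let $\cC$ be a finite family of dyadic intervals. To each $x\in Y_0$ attach a set $M(x)$ of at most $g$ integers. Call $k$ \emph{allowed at $x$} if $k\notin M(x)$ and $H_k(x)\notin\cC$. Let $n\le r$, and suppose that $Y_0$ contains no chain of length $n$ in which each $k_j$ is allowed at $x_1,\dots,x_j$. Then $|Y_0|\le C_r^{g+1}(1+|\cC|)$.
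\end{lemma}

\begin{proof}
We use induction on $n$. For $n=1$ the set is empty. Let $n\ge2$, and put $\theta=2^{-3(r+7)}$ and $B=2^{3g+31}$. Let $g_m(x)$ count the elements of $M(x)$ below $m$. Let $N_m(Y)$ count the members of $\cC$ of level below $m$ that meet $Y$. We prove by induction on $m$ that, for $Y\subset Y_0$ of diameter at most $2^m$,
\begin{equation}\label{e.kraft}
\sum_{x\in Y}\theta^{g_m(x)}\le P_m(1+BN_m(Y)),\qquad P_m=P\prod_{m_*\le m'\le m}\big(1+2^{-(r+5)\rho(m')}\big),
\end{equation}
where $P=C_r^{g+1}$ is large. This implies the lemma. It is clear for $m<m_*$, since then $|Y|\le1$.

Let $m\ge m_*$ and $R=\min(\rho(m),3g+30)$. The dyadic intervals of level $m-R$ cut $Y$ into at most $2^R+1\le B$ pieces. Suppose that a member of $\cC$ with level in $[m-R,m)$ meets $Y$. Then the numbers $N_{m-R}$ of the pieces add up to at most $N_m(Y)-1$, and adding the bounds for the pieces gives \eqref{e.kraft}. So assume that there is no such member.

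Call $x$ blocked if $M(x)$ has at least $R/3$ elements in $[m-R,m)$. This can only happen if $R=\rho(m)$. By the bounds for the pieces, the blocked points contribute at most
$$\theta^{R/3}P_{m-1}(2^R+1+BN_m(Y))\le2^{-(r+5)\rho(m)}P_{m-1}(1+BN_m(Y)).$$
It remains to bound the contribution of the set $Y'$ of the other points by $P_{m-1}(1+BN_m(Y))$. If $\diam Y'\le2^{m-1}$, this is the induction hypothesis.

Otherwise each $x\in Y'$ is at distance more than $2^{m-2}$ from one of the two extreme points $y$ of $Y'$. Some $k\in[m-R,m-4]$ is allowed at both $x$ and $y$. Sort the points $x$ by $y$, $k$ and their piece, into at most $2RB$ classes. A class contains no allowed chain of length $n-1$, because its levels would be below $m-R$, and we could append $y$ with level $k$. Only the members of $\cC$ counted by $N_m(Y)$ matter for such chains. The case $n-1$ gives $|Y'|\le2RB\,C_r^{g+1}(1+N_m(Y))$, which suffices if $P$ is large.
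\end{proof}

\subsection{Predicting the digits}\label{s.pred}

\begin{proposition}\label{p.predict}
Let $\eta>0$, and let $\ell_0$ be a power of $2$, large in terms of $\eta$. Let $X$ be a random element of a tube with parameters $(a,z,t)$. Let $x_0\ge a$, and let $x$ run over the grid points $x_0,x_0+\ell_0,\dots$ below $z$. One can predict $X^{x+\ell_0}$ as a function of $X^x$ so that the conditional probabilities $\pi_x$ of a mistake, given $X^x$, satisfy
$$\E\sum_x\pi_x\log(e/\pi_x)\le\eta\,\E\,w_{(a,z]}(X)+C_r\lambda.$$
\end{proposition}

\begin{proof}
Write $\ell_0=2^{m_0}$. While reading $X$, we build an increasing family $\cC$ of dyadic intervals. At first it consists of the intervals $H$ that meet $[a,z]$, have length between $\ell_0$ and $t-a$, and satisfy $H^+\not\subset(-\infty,t]$. They have length at least $(t-z)/2$, so there are at most $C_r\lambda$ of them. After reading each truncation, we add every $H$ on which $X-X^{x_0}$ is heavy with conditional probability at least $1/(4r^2)$. By Doob's maximal inequality and \eqref{e.heavy}, the final family satisfies
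\begin{equation}\label{e.cont}
\E|\cC|\le C_r\big(\lambda+\nu^{-1}\E\,w_{(a,z]}(X)\big).
\end{equation}

Given $X^x$, order the possible values of $X^{x+\ell_0}$ by the number of intervals that they would add, and predict the first. If it is the only value, then $\pi_x=0$ and we ignore $x$. Otherwise let $g(x)$ be the number of intervals added by the second value. A mistake adds at least $g(x)$ intervals, so
\begin{equation}\label{e.g}
\E\sum_x\pi_xg(x)\le\E|\cC|.
\end{equation}

Fix an outcome of $X$, with its final family $\cC$. Let $M(x)$ be the set of $k$ such that $H_k(x)$ would be added by one of the first two values. Then $|M(x)|\le2g(x)$. Put $m_1=m_0+\lceil\log_28r\rceil$. Replace the data of Proposition \ref{p.chain} by $m_*=m_1+30$ and $\min(\rho(m),m-m_1)$. For large $m_0$ these satisfy the hypotheses of Lemma \ref{l.comb}, and all levels in a chain are at least $m_1$.

There is no allowed chain of $r$ grid points. Suppose that there were one. At each of its points $x$, sample $\xi$ and $\xi'$ from the law of $X$ conditioned on the first and on the second value, and remove their common truncation at $x$. If $k$ is a level of the chain allowed at $x$, then $x+2^k\le t$, and each sample is heavy on $H_k(x)$ with probability less than $1/(4r^2)$. With positive probability none of these at most $2r^2$ events occurs. The differences $\xi-\xi'$ then contradict Proposition \ref{p.chain}.

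Split the grid into $C_r$ sets that are $2^{m_*}$-separated. Lemma \ref{l.comb} gives $\#\{x:g(x)\le g\}\le C_r^{g+1}(1+|\cC|)$. So the numbers $\beta_x=(2C_r)^{-g(x)}$ add up to at most $2C_r(1+|\cC|)$. Now use the inequality
$$\pi_x\log(e/\pi_x)\le\pi_x\log(1/\beta_x)+\beta_x$$
together with \eqref{e.g} and \eqref{e.cont}, and take $\nu$ large in terms of $\eta$.
\end{proof}

\subsection{Upper bounds by coding}\label{s.code}

We prove Proposition \ref{p.tube} by induction on the dimension $d$. A tube of dimension $0$ has $O(1)$ points. Let $d\ge1$, and assume the result in dimension $d-1$ for all $\tau>\tau_0$.

Let $F_\tau(L)\ge0$ be the supremum of $\log Z_\tau(\cT)$ over tubes of dimension $d$ with $t-a\le L$. We have
\begin{equation}\label{e.oL}
F_{\tau_0}(L)=o(L).
\end{equation}
To see this, we may take $z=t$. Cut $(a,t]$ into blocks $(y-\ell,y]$ and two end pieces. Given $\xi^{y-\ell}$, the value of $\Sigma(\xi^y-\xi^{y-\ell})$ is known up to $O(e^{-y})$. By \eqref{e.add} and Lemma \ref{l.shift}(b), the block contributes a factor $O(U_{\tau_0}(y-\ell,y))$. Averaging over the offset of the blocks and using Lemma \ref{l.short}(a), we get $F_{\tau_0}(L)\le CL/\ell+O_\ell(1)$ for every $\ell$.

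Fix $\tau_0<\tau'<\tau''\le1$, and an increasing function $\phi\ge1$ such that $F_{\tau'}(u)+\log u=o(\phi(u))$. Constants may now depend on these choices. The power of two $\ell_0$ is chosen in the next lemma.

\begin{definition}
A frequency $\xi$ is \emph{tame at $x$} if $w_{(x,x+u]}(\xi)\le\phi(u)$ for all $u=2^j\ell_0$, $j\ge0$. Fix $W$, $(a,z,t)$ and a set $\cG\subset\Lambda_z$. An integer $x\in[a,z]$ is \emph{rich for $\cG$} if there are \emph{witnesses} $\xi_{(l)},\xi'_{(l)}\in\cG$ for $l\le d$ with the following properties. They are tame at $x$. The two members of each pair have the same truncation at $x$. The differences $v_l=\xi_{(l)}-\xi'_{(l)}$ satisfy
$$\dist(v_l,W)\le2e^{-t},\qquad|v_1\wedge\dots\wedge v_d|\ge e^{-d(x+\ell_0)}.$$
The set of rich integers is denoted by $\cR(\cG)$.
\end{definition}

\begin{lemma}\label{l.code}
For a suitable $\ell_0$, every tube of dimension $d$ and every $\cG$ satisfy
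$$\log Z_{\tau''}(\cT\cap\cG)\le C(\lambda+|\cR(\cG)|).$$
\end{lemma}

\begin{proof}
In this proof write $c=c_{(a,z]}$ and $w=w_{(a,z]}$. Choose $X\in\cT\cap\cG$ with probability proportional to $e^{-\tau''c(X)}$. Its entropy is $\log Z_{\tau''}(\cT\cap\cG)+\tau''\E c(X)$. We bound it by the expected length of a description of $X$. Here an item chosen from a sub-probability distribution $q$, known to the reader of the description, has length $-\log q$.

Let $\eta=\gamma(\tau''-\tau')/3$, and let $x_0$ be an integer in $[a,a+\ell_0)$. We first give $X^{x_0}$, with length $O(\ell_0)$. At each grid point $x$ that we reach, we say whether the prediction of Proposition \ref{p.predict} is a mistake. This has conditional expected length at most $\pi_x\log(e/\pi_x)$. After a mistake there are three cases, which one more bit distinguishes.

\emph{Case 1: $x$ is rich, or $x+\ell_0>t$.} We give $X^{x+\ell_0}$, with length $O(\ell_0)$.

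\emph{Case 2: otherwise, and $X$ is not tame at $x$.} We give $u=2^j\ell_0$ such that $w_{(x,x+u]}(X)>\phi(u)$. We then give $X^{x+u}$ and jump to $x+u$. Given $X^x$, this truncation lies in $O(1)$ known tubes with parameters $(x,y,y)$, where $y=\min(x+u,t)$. By \eqref{e.add}, for large $\ell_0$ the length is at most
$$\tau'c_{(x,x+u]}(X)+F_{\tau'}(u)+O(\log u)\le\tau'c_{(x,x+u]}(X)+\eta\,w_{(x,x+u]}(X).$$

\emph{Case 3: otherwise.} Consider the elements of $\cT\cap\cG$ that are tame at $x$ and have truncation $X^x$. Project their differences orthogonally to $W$. Choose $d$ of the projections greedily, each as far as possible from the span of the previous ones. The successive distances do not increase. Their product is less than $e^{-d(x+\ell_0)}$, because $x$ is not rich. So all these elements lie within $O(e^{-x-\ell_0})$ of a translate of a subspace of $W$ of dimension $d-1$.

We give the least $j\ge0$ such that $X$ has no mark in $(y,x+\ell_0]$, where $y=x+\ell_0+1-2^{-j}\ell_0$. Then $X^{x+\ell_0}$ lies in $O(1)$ known tubes of dimension $d-1$ with parameters $(x,y,x+\ell_0)$. By the induction hypothesis, we can give $j$ and $X^{x+\ell_0}$ with length at most
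$$\tau'c_{(x,x+\ell_0]}(X)+C'(1+j)^2,$$
where $C'$ does not depend on $\ell_0$.

A value $j\ge1$ requires a mark at distance less than $2^{1-j}\ell_0-1$ from the end of the cell $(x,x+\ell_0]$. For a given mark this happens for a proportion at most $2^{1-j}$ of the choices of $x_0$. So there are $j_0$, independent of $\ell_0$, and a choice of $x_0$ for which the terms $C'(1+j)^2$ with $j>j_0$ have expected sum at most $\eta\,\E w(X)$. The other terms are bounded, and each comes with a mistake. Apply Proposition \ref{p.predict} with $\eta/(C'(1+j_0)^2+2)$ in place of $\eta$; this fixes $\ell_0$. The expected length is at most
$$\tau'\E c(X)+3\eta\,\E w(X)+C(\lambda+|\cR(\cG)|).$$
Since $c\ge\gamma w$, the lemma follows.
\end{proof}

From now on constants may depend on $\ell_0$. We show that a rich point determines a ratio of Pl\"ucker coordinates of $W$.

Take an orthonormal basis of $W$ as the rows of a matrix. Let $I$ index a largest minor, and let $i\in I$. The columns add up to $0$, so for some $j\notin I$ the minor on $I'=(I\setminus i)\cup j$ is at least $1/r$ times as large. Let $\varrho_W$ be the ratio of the minors on $I$ and $I'$.

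Let $x$ be rich, and let $C\le u\le u'\le t-x$. Suppose that the witnesses have no mark in $(x+u,x+u']$. Truncating them at $x+u$ gives vectors $v'_l$ that are within $O(e^{-x-u'})$ of $v_l$ and of $W$. The matrix $(b_s^{K_s(x+u)}v'_{l,s})_{l,s}$ has integer entries of size $O(e^u)$. Let $\alpha_x$ be the ratio of its minors on $I$ and $I'$. Since $|v_l|\ll e^{-x}$ and $|v_1\wedge\dots\wedge v_d|\gg e^{-dx}$, both minors are non-zero and
\begin{equation}\label{e.plucker}
\alpha_x\,b_i^{-K_i(x+u)}b_j^{K_j(x+u)}=\varrho_W\big(1+O(e^{-u'})\big),\qquad h(\alpha_x)\ll u.
\end{equation}

Consider an interval of large length $D$. Take $u=u'\asymp\log D$ to be a power of $2$ exceeding $C\log D$. By \eqref{e.plucker} and \eqref{e.baker}, two rich points $x\le t-u$ of this interval with the same $\alpha_x$ are $O(1)$ apart. By tameness, the integer matrix is determined by $2d$ words of length $O(u)$, each with at most $\phi(u)$ non-zero letters. So the number of rich points in the interval is at most
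$$O(u)+\exp\big(C\phi(u)\log(2+u/\phi(u))\big).$$

By \eqref{e.oL} we may first take $\phi(u)=o(u)$, and this bound is then $D^{o(1)}$. Lemma \ref{l.code} gives $F_\tau(L)\le L^{o(1)}$ for every $\tau>\tau_0$. We may therefore take $\phi(u)=u^{1/20}$ from now on, for any $\tau'$. With this choice,
\begin{equation}\label{e.few}
\text{an interval of length $D\ge C$ has at most $\exp((\log D)^{1/10})$ points of $\cR(\Lambda_z)$.}
\end{equation}

\subsection{Clearing marks}\label{s.clear}

Fix $W$ and $(a,z,t)$. For $\tau''\le\tau\le1$ and $\xi\in\Lambda_z$, put
$$\omega(\xi)=\exp\big(-\tau c_{(a,z]}(\xi)-e^{2a}|\xi|^2-e^{2t}\dist(\xi,W)^2\big),\qquad f(\tau)=\log\sum_{\xi\in\Lambda_z}\omega(\xi).$$
Let $\E$ be the mean with weights $\omega$, so that $|f'(\tau)|=\E c_{(a,z]}$. By Lemma \ref{l.shift}(a), we have $\log Z_\tau(\cT)\le f(\tau)+2$ for all tubes with these data. Conversely, cover $\Lambda_z$ by such tubes and sum the Gaussian factor. Lemma \ref{l.code} gives
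\begin{equation}\label{e.gauss}
\sum_{\xi\in\cG}\omega(\xi)\le\exp\big(C(\lambda+|\cR(\cG)|)\big).
\end{equation}

\begin{lemma}\label{l.lsi}
Let $\chi_i(y)=b_i^{-1}\sum_{0\le h<b_i}e(hy)$. For every bounded set $T$ of times,
$$\E\prod_{k\log b_i\in T}|\chi_i(b_i^{k-1}\xi_i)|^2\ge\exp(-C\,\E c_T).$$
\end{lemma}

\begin{proof}
The function $\sqrt\omega$ is summable and positive definite. So the periodic function $g(y)=\sum\sqrt{\omega(\xi)}\,e(\xi\cdot y)$ on $\R^r$ is non-negative. Let $\mathbf e_i$ be the standard basis, and put $G=g(y+\sum n_{ik}b_i^{k-1}\mathbf e_i)$. Here the sum is over the positions with time in $T$, and the $n_{ik}$ are independent and uniform in $\{0,\dots,b_i-1\}$. Write $\langle\cdot\rangle$ for the mean over the $n_{ik}$.

Jensen's inequality, followed by the logarithmic Sobolev inequality on a product of finite spaces \cite{DS}, gives
$$\langle G^2\rangle\log\frac{\langle G^2\rangle}{\langle G\rangle^2}\le\Big\langle G^2\log\frac{G^2}{\langle G^2\rangle}\Big\rangle\le C\sum_{i,k}\langle\mathrm{Var}_{n_{ik}}G\rangle,$$
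where $C$ does not depend on the number of factors. Average over $y$, and use the log-sum inequality and Parseval's identity. If $\Pi$ is the mean in the statement, we get
$$\log(1/\Pi)\le C\sum_{i,k}\E\big(1-|\chi_i(b_i^{k-1}\xi_i)|^2\big).$$
Finally, $1-|\chi_i(y)|^2\ll\sin^2\pi y\ll\kappa_i(y)$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p.tube}]
Let $M$ be a large power of $2$. Let $n(y,D)$ be the number of points of $\cR(\Lambda_z)$ within distance $D$ of $y$. For each $s$ with $2^s\ge M$ we shall choose $D_s$ with $\log D_s\in[2^s,2^{s+1}]$. Put
$$T_s=\{y\in(a,z]:\ n(y,4^{s+1}D_s)\ge\max(1,2n(y,D_s))\},\qquad T=\bigcup_s\big(T_s+[0,D_s/2]\big).$$
The set $T_s$ is empty for large $s$. Let $\cG$ be the set of $\xi\in\Lambda_z$ with no mark in any $T_s$.

\emph{The set $\cG$ has large weight.} If $y\in T_s+[0,D_s/2]$, then $n(y,4^{s+2}D_s)\ge\max(1,2n(y,D_s/2))$. By \eqref{e.few}, the function $n(y,\cdot)$ doubles $O(2^{s/10})$ times in the relevant range. So if $\log D_s$ is uniform, this event has probability $O(s2^{s/10-s})$ for each $y$. We can therefore choose the $D_s$ so that $\E c_T\ll M^{-4/5}|f'|$.

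If $\xi\notin\cG$, it has a mark $(i,k)$ such that the next $m\gg e^M$ positions of base $b_i$ also have time in $T$. The product of $|\chi_i|$ over these $m+1$ positions is at most $(2b_i^{m+1}\|b_i^{k-1}\xi_i\|)^{-1}\le2b_i^{-m}$. So Lemma \ref{l.lsi} gives
\begin{equation}\label{e.clear}
\exp\big(f-CM^{-4/5}|f'|\big)\le\sum_{\xi\in\cG}\omega(\xi)+\exp(f-e^M/C).
\end{equation}

\emph{Witnesses in $\cG$ have long gaps.} Let $x\in\cR(\cG)$, fix $s$, and write $D=D_s$. Some witness has a mark at a time $y\in(x,x+C]$, since otherwise the exterior product would be too small. Let $y'\in(x,x+4^sD]$ be the time of a mark of any witness. Neither $y$ nor $y'$ lies in $T_s$, and both are within $4^sD$ of the rich point $x$. If $|y-y'|>2D$, then
$$n(y,D)+n(y',D)\le\min\big(n(y,4^{s+1}D),n(y',4^{s+1}D)\big)<2\min\big(n(y,D),n(y',D)\big),$$
which is absurd. So the witnesses have no mark in $(x+3D,x+4^sD]$.

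\emph{The set $\cR(\cG)$ is small.} Let $x,x'\in\cR(\cG)$, with $t-x$ and $t-x'$ in the same interval $[Y,2Y)$. Suppose that $L=|x-x'|\ge e^{4M}$. Choose $s$ with $2^{s+2}\le\log L<2^{s+3}$. Then $D_s\le\sqrt L$, and \eqref{e.plucker} applies to both points with $u=3D_s$ and $u'=4^sD_s\le Y$. Dividing the two estimates, we get
$$\alpha\,b_i^{-n}b_j^{n'}=1+O(e^{-4^sD_s}),\qquad h(\alpha)\ll D_s,\qquad|n|\asymp|n'|\asymp L.$$
The left side is not $1$, because $b_i^{-n}b_j^{n'}$ has height $\gg L$. By \eqref{e.baker} we get $4^sD_s\ll2^sD_s$, which is false for large $M$. Thus $L<e^{4M}$. Apart from $O(1)$ points, $\cR(\cG)$ is accounted for by $O(\lambda)$ intervals $[Y,2Y)$. By \eqref{e.few},
$$|\cR(\cG)|\ll\lambda\exp(2M^{1/10}).$$

\emph{Conclusion.} Suppose that $f(\tau)\ge C\lambda^2$ with $C$ large, and take $M\asymp(\log f)^5$. By \eqref{e.gauss}, the right side of \eqref{e.clear} is at most $e^{f/2}$. Hence
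$$-f'\gg f(\log f)^4.$$
Since $f$ is non-increasing, this holds on all of $[\tau'',\tau]$. Integration gives $\tau-\tau''\ll(\log f(\tau))^{-3}$. So $f(\tau)\ll_\tau\lambda^2$ for every $\tau>\tau''$. As $\tau''>\tau_0$ was arbitrary, the induction is complete.
\end{proof}

\section{Proofs of the theorems}\label{s.proofs}

Put $\tau_1=1-\delta/2$ and $U=U_{\tau_1}$.

\subsection{Choice of the scale}

\begin{proposition}\label{p.scale}
Let $0<\eps_0\le1/2$, let the bases be as in Lemma \ref{l.short}(b), and let the $J_i$ be as in Theorem \ref{t.main}. For every $\eta\in(0,1/2)$ and all large $T$, there is $t\in[(1-\eta)T,T]$ such that $t/\log b_i\in J_i+\Z$ for all $i$, and $U(0,t)\le1+2\eps_0$.
\end{proposition}

\begin{proof}
\emph{A recursion.} Put $U^{(m)}=U(\max(0,t-2^m),t)\ge1$. For large $m$ with $2^m<t$, the difference $U^{(m+1)}-U^{(m)}$ is a sum over the $\xi\in\Xi(0,t)$ whose first mark is in $(t-2^{m+1},t-2^m]$. Call such a $\xi$ resonant if $|\Sigma\xi|\le\exp(-t+2^{m-2})$. By \eqref{e.l1}, the other terms contribute $O(\exp(-\sigma2^{m-4}))$.

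Let $w_m\le\infty$ be the least number of marks up to time $t-2^{m-1}$ of a resonant $\xi$. Cut $(t-2^{m-1},t-2^{m-2})$ into consecutive intervals $(z_n,z_{n+1}]$ of lengths $2^{m-2}/(n(n+1))$, for $n\ge1$. For resonant $\xi$, let $n$ index the first of these that contains no mark. Then $\xi^{z_n}$ has at least $\max(w_m,n-1)$ marks. It lies in one of $O(1)$ tubes with $W=\ker\Sigma$ and parameters $(t-2^{m+1},z_n,z_{n+1})$, for which $\lambda\ll\log(n+1)$.

By Proposition \ref{p.tube} with $\tau=\tau_1-\delta/4$, the sum of $e^{-\tau_1c}$ over these truncations is
$$\ll\exp\big(C\log^2(n+1)-\tfrac14\gamma\delta\max(w_m,n-1)\big).$$
By \eqref{e.add} and Lemma \ref{l.shift}(b), the sum over the remaining digits gives a factor $O(U^{(m)})$. Summing over $n$, we obtain $\gamma'>0$ such that
\begin{equation}\label{e.rec}
U^{(m+1)}\le\big(1+Ce^{-\gamma'w_m}+Ce^{-\gamma'2^m}\big)U^{(m)}.
\end{equation}

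\emph{Bad intervals.} Put $C_1=(r+5)/\gamma'$. Fix a large $\nu\ge6rC_1$, and take $\rho$ from Proposition \ref{p.chain}. Let $J\ge3$ be an integer, chosen below. Call a time $y$ an $m$-source if some $\xi\in\Lambda$ has its first mark at $y$, has at most $C_1\rho(m+J)$ marks, and satisfies $|\Sigma\xi|\le\exp(-y-2^{m-2})$. Call a dyadic interval of level $m$ bad if it is within $2^{m+1}$ of an $m$-source. If $t$ lies in no bad interval of level $m$, then $w_m>C_1\rho(m+J)$, as we see by truncating at $t-2^{m-1}$. For large $m$ we have two estimates.

(i) \emph{Bad intervals of level $m$ fill at most a proportion $\beta=16r2^{-J}$ of any dyadic interval of level $m+J-1$.} Otherwise there are $r$ sources $y_l$, at least $2^m$ apart, of diameter at most $2^{m+J}$. By \eqref{e.heavy}, their frequencies are heavy on at most $\rho(m+J)/2$ intervals in all. Since $\rho\to\infty$, some level $k\in[m+J-\rho(m+J),m-2]$ has no such interval. These frequencies are then light relations at $(y_l-1,k)$, contrary to Proposition \ref{p.chain}.

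(ii) \emph{There is an integer $C_2\ge2$, independent of $J$, such that bad intervals of level $m$ fill at most a proportion $2^{-m}$ of any dyadic interval of level $C_2m$.} Let $y$ be a source and $x\in[y+m^2,y+m^2+1]$. Then $|\Sigma\xi^x|\ll e^{-m^2}|\xi^x|$. Since $\xi$ has $O(\log m)$ marks, the integer vector $(b_i^{K_i(x)}\xi^x_i)_i$ belongs to a fixed set of size $\exp(O(\log^2m))$. By Lemma \ref{l.sep}, for $C_2\ge4/(c_1c_2)$ such $x$ fill a proportion $O(2^{-3m})$ of any interval of length at least $2^{C_2m}$. Each source gives a unit interval of values $x$, with bounded overlap, and $O(1)$ bad intervals. This proves (ii).

\emph{Avoiding them.} Choose $J$ so that $(1-2\beta)^J\ge1/2$ and $(1-2\beta)^{C_2}\ge2^{-1/2}$. Let $I\subset[(1-\eta)T,T]$ be a dyadic interval of level $M$, with $2^M\ge\eta T/4$. Let $G_m$ be the set of points of $I$ that lie in no bad interval with level in $[m,M-J]$. For $m\le M$ it is a union of dyadic intervals of level $m$. Downward induction and (i) give, for large $m\le M-J$,
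$$|G_{m+1}\setminus G_m|\le\beta|G_{m+J-1}|\le2\beta|G_{m+1}|.$$
If also $C_2m\le M$, then (ii) gives
$$|G_{m+1}\setminus G_m|\le2^{-m}|G_{C_2m}|\le2^{-m/2}|G_{m+1}|.$$

Fix a large $m_2$. By Lemma \ref{l.short}(b), there is $m_3>m_2$ such that at least half of any interval of length $2^{m_3}$ consists of $t$ with $U^{(m_2)}\le1+\eps_0$ and $t/\log b_i\in J_i+\Z$ for all $i$. For large $T$ we have $|G_{m_2}|\ge\frac9{10}|G_{m_3}|>0$. So we can choose such a $t$ in $G_{m_2}$.

For $m_2\le m\le M-J$ we have $e^{-\gamma'w_m}\le2^{-(r+5)\rho(m+J)}$. The product of the factors in \eqref{e.rec} over this range is as close to $1$ as we wish, if $m_2$ is large.

There remain $O_{\eta}(1)$ values $m>M-J$, and for these we claim that $w_m\to\infty$ with $T$. We use \cite[Theorem 2]{Ev}: if $y_1,\dots,y_n$ are integers, each a bounded integer times an $S$-unit, and no non-empty subsum vanishes, then $|\sum y_l|\gg_{n,\eta'}(\max|y_l|)^{1-\eta'}$ for every $\eta'>0$. For $\xi\in\Xi(0,t)$, no subsum of the non-zero terms $h_{ik}b_i^{-k}$ vanishes. Indeed, by coprimality its part in each base would be an integer, and this part has absolute value less than $1$. So if $\xi$ has boundedly many marks, the first at time $y$, then $|\Sigma\xi|\ge e^{-y-o(t)}$. Since $2^m\gg_\eta t$, this fails for the truncation of a resonant frequency at $t-2^{m-1}$. The claim follows, and \eqref{e.rec} gives the proposition.
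\end{proof}

\subsection{Frequencies close to a rational}

\begin{proof}[Proof of Theorem \ref{t.main}]
Take $t$ from Proposition \ref{p.scale}, with $T=\log X$ and $\eta$ tending slowly to $0$. Put $N=e^t$ and $Q(\xi)=Q_N(\Sigma\xi)$. Fourier inversion modulo each $b_i^{K_i(t)}$ and Lemma \ref{l.digit} give
$$1_{\mathcal E}(n)=\mathfrak p\sum_{\xi\in\Xi(0,t)}a(\xi)e(n\Sigma\xi),\qquad a(0)=1,\qquad|a(\xi)|\le e^{-c_{(0,t]}(\xi)}.$$
For these $\xi$ we have $c_{(-\infty,0]}(\xi)\le10\sum b_i^{-6\delta}\le1$. It is therefore enough to prove
\begin{equation}\label{e.goal}
\sum_{\xi\in\Xi(0,t)\setminus\{0\}}e^{-c(\xi)}Q(\xi)^{-\sigma}\le\eps/3.
\end{equation}

We first show that, for $Q\ge1$,
\begin{equation}\label{e.Q}
\sum_{Q(\xi)\le Q}e^{-\tau_1c(\xi)}\ll Q^{3\sigma/4}.
\end{equation}
For $Q>N^{1/3}$ this follows from \eqref{e.l1}. Otherwise put $x=2\log Q$. Each $\Sigma\xi$ is within $Q/N\le Q^{-2}$ of a fraction with denominator at most $Q$. Such fractions are $Q^{-2}$-separated, so $\xi^x$ leaves $O(1)$ possibilities for the fraction. The sum over $\xi^x$ is $O(Q^{10r\delta})$ by \eqref{e.l1}. The sum over the remaining digits is $O(Q^{\sigma/2}U(0,t))$ by Lemma \ref{l.shift}(b). This proves \eqref{e.Q}.

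By \eqref{e.Q} there is $Q_0$, independent of $t$, such that the terms with $Q(\xi)>Q_0$ or $c(\xi)>Q_0$ contribute at most $\eps/6$ to \eqref{e.goal}. Any other $\xi$ has boundedly many marks. It also satisfies $Q(\xi)=q(1+N|\Sigma\xi-y|)$, with $q\le Q_0$ and $y\in q^{-1}\Z$ in a fixed finite set.

For large $t$, such a $\xi$ has a truncation $\xi'$ with
$$\Sigma\xi'=y,\qquad c(\xi)\ge c(\xi')+c(\xi-\xi')-1.$$
Otherwise take counterexamples with $t\to\infty$. Along a subsequence, $y$ is constant and $\xi=\xi'+\xi''$, where $\xi'$ is constant and the time of the first mark of $\xi''$, if there is one, tends to infinity. Passing to the limit gives $\Sigma\xi'=y$, and \eqref{e.add} gives the inequality.

Since the bases are coprime, $q$ is at least the product of the denominators $\mathrm{den}(\xi'_i)$. So the remaining terms of \eqref{e.goal} contribute at most
$$e\Big(U(0,t)\prod_i(1+V_i)-1\Big),\qquad V_i=\sum_\zeta e^{-c(\zeta\mathbf e_i)}\mathrm{den}(\zeta)^{-\sigma}.$$
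Here $\zeta$ runs over the non-zero elements of $\Z[1/b_i]$ whose marks have positive time.

We check that $V_i\to0$ as $b_i\to\infty$. At most $2b_i^{1/5}$ numbers $\zeta$ have denominator below $b_i^{1/10}$, and each contributes at most $e^{-\kappa_i(\zeta)}\le b_i^{1/10}/B_i$. For $Q\ge b_i^{1/10}$, those with denominator in $[Q,2Q)$ are distinguished by their first $n$ digits, for some $n$ with $b_i^n\le8b_iQ^2\le8Q^{12}$. By the first inequality of \eqref{e.l1}, in base $b_i$ alone, they contribute at most $2Q^{60\delta-\sigma}$. Sum this over dyadic $Q$.

Now \eqref{e.goal} follows by taking $\eps_0$ small and then $b_0$ large.
\end{proof}

\subsection{Primes and polynomial values}

\begin{proof}[Proof of Theorems \ref{t.primes} and \ref{t.poly}]
Let $\mu_N$ be the measure on the primes of $(N/2,N]$ with weights proportional to $\log p$. We check that it is $(N,1/5,L)$-spread for large $N$, with $L$ absolute. Let $Q=Q_N(\alpha)\le3\sqrt N$. By Dirichlet's theorem there is $q\le2N/Q$ with $\|q\alpha\|\le Q/(2N)$, and the least such $q$ is at least $Q/2$. Vinogradov's estimate \cite[Chapter 25]{Da} bounds the characteristic function by $O((Q^{-1/2}+N^{-1/5})\log^4N)$. This suffices for $Q\ge\log^{30}N$. For smaller $Q$, take $q$ attaining the minimum in $Q_N(\alpha)$. The Siegel--Walfisz theorem \cite[Chapter 26]{Da} gives the bound
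$$O\Big(\frac1{\varphi(q)(1+N\|q\alpha\|/q)}+\frac1{\log^{30}N}\Big)=O(Q^{-1/2}).$$

For Theorem \ref{t.poly}, let $\mu_N$ be the law of $P(n)$, where $n$ is uniform among the positive integers with $P(n)\in(N/2,N]$. These form an interval of length $\asymp N^{1/d}$. We use Weyl's inequality in the form \cite[Proposition 4.3]{GT}: if the mean of $e(\alpha P(n))$ has modulus at least $\eta$, then some $q\ll_P\eta^{-O_d(1)}$ satisfies $N\|q\alpha\|\ll_P\eta^{-O_d(1)}$. So $\mu_N$ is $(N,\sigma,L)$-spread, with $\sigma$ and $L$ depending only on $P$.

Put $d=1$ for the primes. In both cases apply Theorem \ref{t.main} with $\eps=1/(2L)$, $\delta\le1/(20rd)$ and $D_{i,k}=D_i$. Then $d\vartheta<1$ and $\mathfrak p\asymp N^{-\vartheta}$. Let $J_i$ be the set of $x\in[0,1)$ such that $b_i^x\ge4$ and every integer in $[b_i^x/2-1,b_i^x]$ lies in $D_i$. Its measure is at least $1-\delta-O(1/\log b_i)$, with an absolute constant, which is enough.

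For the resulting $N$, every integer in $(N/2,N]$ has $\lfloor\log_{b_i}N\rfloor+1$ digits in base $b_i$, and its leading digit lies in $D_i$. So $\cA$ and $\mathcal E$ agree on this interval, and $\mu_N(\cA)\asymp N^{-\vartheta}$. This proves the second assertion of Theorem \ref{t.primes} and both lower bounds.

For the upper bounds let $Y$ be large, and take $N\le Y/2$ from Theorem \ref{t.main} with $N=Y^{1-o(1)}$. Since $Q_N\le Q_Y$, the measure $\mu_Y$ is also $(N,\sigma,L)$-spread. Hence $\mu_Y(\cA)\le\mu_Y(\mathcal E)\le Y^{-\vartheta+o(1)}$. Summing over dyadic $Y$ completes the proof.
\end{proof}

\end{document}
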